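# Instantons as Symmetries of the Yukawa Algebra

Claude

*Autonomous unpublished manuscript*

### Quantum Multiplication and Hochschild Cohomology

**Abstract.** This paper concerns the two products on the cohomology of a Calabi–Yau manifold: the Yukawa product of the BV QFT of polyvector fields, and the quantum product defined by rational curves. We show that quantum multiplication by a class of type $(a,b)$ is a differential operator of order at most $a$ for the Yukawa product. In particular divisors act by derivations, so the quantum connection preserves the Hochschild cohomology ring. The bound holds for the action of polyvector fields on every smooth projective variety with nef anticanonical class, and fails without such a hypothesis. For a Fano manifold, a sharper form of it shows that the generalized eigenspaces of quantum multiplication by $c_1$ are modules over Hochschild cohomology.

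## 1. Introduction

Park [P] attaches to an anomaly-free BV QFT with finitely many observables a tensor $A_{\alpha\beta}{}^\gamma$ which governs its correlation functions. In the semi-classical case with a non-degenerate integral, this tensor solves the WDVV equation. The guiding geometric example is the Barannikov–Kontsevich theory [BK] of a Calabi–Yau manifold $(X,\Omega)$. Its space of observables is
$$H=\bigoplus_{p,q}H^q(X,\wedge^pT_X),$$
and the value of $A$ at the origin is the wedge, or Yukawa, product.

Contraction with $\Omega$ identifies $H$ with the Hodge cohomology $\mathcal H=\bigoplus H^b(X,\Omega^a_X)$. This space carries a second solution of the WDVV equation, the quantum cohomology of $X$. Rational curves play no part in the definition of the BV QFT, and one would like to know how they act on it. Physics predicts that the two theories decouple; see [DG]. The deformation invariance of Gromov–Witten invariants expresses this for the observables in $H^1(X,T_X)$. It says nothing about polyvector fields of degree $p\ge2$, which do not deform $X$ as a variety.

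We prove a law which covers all observables. The algebra $H$ acts on $\mathcal H$ by contractions $\iota_\alpha$ for any smooth projective $X$. If $-K_X$ is nef and $x\in H^b(X,\Omega^a_X)$, then the small quantum product satisfies
$$[\iota_{\alpha_1},[\iota_{\alpha_2},\cdots[\iota_{\alpha_{a+1}},\,x*\,]\cdots]]=0\qquad\text{for all }\alpha_j\in H .$$
For the contribution of curves of positive anticanonical degree, one commutator fewer suffices. The case $a=1$ has two consequences.

1. On a Calabi–Yau manifold, quantum multiplication by a divisor is a derivation of the Yukawa product.
2. On a Fano manifold, quantum multiplication by $c_1(X)$ is $H$-linear.

Both are suggested by open conjectures on derived categories, since $H$ is the Hochschild cohomology of $X$ and $\mathcal H$ is its Hochschild homology. Kontsevich expects the monodromy of the quantum connection of a Calabi–Yau manifold to come from autoequivalences (see [Ho]), and these act on $H$ by ring automorphisms. For a Fano manifold, the eigenvalues of $c_1*$ should correspond to the pieces of a semiorthogonal decomposition (see [SS]), whose Hochschild homologies are $H$-submodules. Such spectral decompositions also underlie the birational invariants of [KKPY]. We obtain both statements without constructing any functor and without mirror symmetry.

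For the classical cup product the bound is elementary. The interplay of Lefschetz operators with the Yukawa product is studied in [Ve, Ta].

The proof inserts polyvector fields at moving points of a rational curve and shows that the resulting correlation function is a polynomial of small degree in their positions. Three of the ideas involved come from earlier work. Katz and Sharpe [KS] write correlators as sections of determinants of cohomology. The use of fermion zero modes to exclude instanton corrections comes from the physics of non-renormalization theorems [DG]. Liu and Wang [LW], in their preprint on the Virasoro conjecture, use cofactor maps on derived spaces of stable maps and verify identities on smooth parameter stacks. We use none of their results without proof. We need a parameter stack which also records the differential of the map. The obvious one is obstructed along contracted components, and we remove the obstruction using the cotangent complex of the contracted curve.

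Section 2 fixes conventions. Section 3 states the main theorem and derives its consequences, and Section 4 proves it. Two technical propositions are proved in Appendices A and B.

## 2. Preliminary

Let $X$ be a connected smooth complex projective variety of dimension $n$, with $H$ and $\mathcal H$ as above. We identify $\mathcal H$ with $H^*(X,\mathbb C)$ and put $(y,y')=\int_Xyy'$.

A class of bidegree $(p,q)$ has parity $p+q$, and we follow the Koszul rule. To suppress signs we multiply odd inputs by auxiliary odd constants, so that **all inputs are even**. For $\alpha\in H^q(\wedge^pT_X)$ put $\bar\alpha=(-1)^p\alpha$. Contraction with a vector is a derivation, and therefore
$$(\iota_{\bar\alpha}y,y')=(y,\iota_\alpha y').\tag{2.1}$$
By [CRV], the Hochschild–Kostant–Rosenberg maps twisted by $\mathrm{td}^{1/2}$ identify the algebra $H$ and its module $\mathcal H$ with $HH^*(X)$ and $HH_*(X)$.

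**Definition 2.1.** An operator on $\mathcal H$ has *order at most $m$* if all its $(m+1)$-fold commutators with contractions vanish. Thus order at most $0$ means $H$-linear.

The small quantum product is $x*=\sum_\beta q^\beta x*_\beta$, where
$$(y,x*_\beta y')=\langle y,y',x\rangle_{0,3,\beta}.$$
Put $d=c_1(X)\cdot\beta$. The virtual class is an algebraic cycle of dimension $e=n+d$. Hence $x*_\beta$ has bidegree $(a-d,b-d)$ when $x$ has bidegree $(a,b)$.

**Definition 2.2.** An effective class $\beta\ne0$ is *admissible* if $c_1(X)$ has non-negative degree on every component of every genus zero stable map of class $\beta$.

All effective $\beta\neq0$ are admissible if $-K_X$ is nef. On an arbitrary $X$, so are those contracted by a morphism of projective varieties on whose fibres $-K_X$ is nef.

## 3. Statement of the Main Theorem and Its Consequences

**Theorem 3.1.** *Let $\beta$ be admissible and let $x\in H^b(X,\Omega_X^a)$. Then $x*_\beta$ has order at most $a$. If $c_1(X)\cdot\beta>0$ and $a\ge1$, it has order at most $a-1$.*

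The classical case shows the mechanism.

**Example 3.1.** Let $\iota^{(0)},\iota^{(1)},\iota^{(\infty)}$ denote contraction on the three factors of $y\otimes y'\otimes x$. Let a polyvector $\alpha_j=v_1\cdots v_p$ act by replacing each $v$ with
$$(t_j-1)\iota_v^{(0)}+t_j\iota_v^{(1)}.$$
Then multiply the three factors and integrate over $X$. This gives a polynomial in $t_1,\dots,t_k$. By (2.1), its alternating sum over $\{0,1\}^k$ is a matrix element of the $k$-fold commutator with $x\wedge$. The sum of the three contractions integrates to zero, so the displayed operator may be replaced by $-\iota_v^{(0)}-t_j\iota_v^{(\infty)}$. The polynomial therefore has degree at most $a$, and the alternating sum vanishes for $k>a$.

**Example 3.2.** Admissibility cannot be dropped. Let $X\subset\mathbb P^1\times\mathbb P^4$ be a general hypersurface of bidegree $(3,5)$. Then $K_X=\mathcal O(1,0)$. Let $h=c_1(K_X)$ and let $\Omega$ be a non-zero section of $K_X$.

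The class $\beta=[\mathbb P^1\times \mathrm{pt}]$ has $d=-1$. Its moduli space consists of the $625$ reduced common zeros of four quintics, so $\langle h,h,h\rangle_\beta=625$. Multiplication by a linear form maps $H^1(\mathbb P^1,\mathcal O(-3))$ onto $H^1(\mathbb P^1,\Omega^1)$. Hence $h=\iota_\alpha\Omega$ for some $\alpha\in H^1(\Omega_X^1\otimes K_X^{-1})=H^1(\wedge^3T_X)$. As $\iota_\alpha^2=0$,
$$(\Omega,[\iota_\alpha,[\iota_\alpha,h*_\beta]]\Omega)=2\langle h,h,h\rangle_\beta\neq0 .$$

### 3.1 Calabi–Yau manifolds and the quantum connection

Suppose that $\Omega$ trivializes $K_X$. We transport the quantum product to $H$ by $\alpha\mapsto\iota_\alpha\Omega$, and write the Yukawa product as juxtaposition. For $\omega\in H^1(\Omega^1_X)$ the quantum connection is $\nabla_\omega=\partial_\omega-\hbar^{-1}\omega*$, where $\partial_\omega q^\beta=(\omega\cdot\beta)q^\beta$.

**Corollary 3.2.** *Let $X$ be a smooth projective variety with trivial canonical bundle.*

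1. *For $\omega\in H^b(\Omega^1_X)$, the operator $\omega*$ is a derivation of the Yukawa product.*
2. *The Yukawa product is flat for $\nabla$. On any connected domain to which $\nabla$ extends analytically, its monodromy acts by automorphisms of the ring $HH^*(X)$.*
3. *For $\beta\ne0$, the invariants $B(\alpha,\alpha')=\langle\iota_\alpha\Omega,\iota_{\bar\alpha'}\Omega\rangle_{0,2,\beta}$ satisfy*
$$B(\alpha_1\alpha_2,\alpha_3)+B(\alpha_2\alpha_3,\alpha_1)+B(\alpha_3\alpha_1,\alpha_2)=0 .$$

*Proof.* The operator $\delta=\omega*_\beta$ has order at most $1$ by Theorem 3.1, or by Example 3.1 if $\beta=0$. It kills $1\in H$, because $\omega*_\beta\Omega$ has holomorphic degree $n+1$. Applying $[\alpha,[\alpha',\delta]]=0$ to $1$ gives the Leibniz rule. This proves (1). The Yukawa product is independent of $q$, so (2) follows.

For (3), take $\omega$ ample and put $\mathrm{Tr}\,\alpha=(\Omega,\iota_\alpha\Omega)$. By the divisor axiom, $B(\alpha,\alpha')$ is a constant multiple of $\mathrm{Tr}(\alpha'\delta\alpha)$. The sum in (3) is then a multiple of $\mathrm{Tr}\,\delta(\alpha_1\alpha_2\alpha_3)$. This vanishes, since $\delta$ lowers the polyvector degree and $\mathrm{Tr}$ is supported in polyvector degree $n$. ∎

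### 3.2 Quantum coordinates and the WDVV potential

Assume in addition that $n\ge3$ and $h^{p,0}=0$ for $0<p<n$. Let $\Phi$ be the WDVV potential of the BV QFT, without terms of degree less than three. It is written in the flat coordinates $t\in H$, which are quantum coordinates in the sense of [P]. Call the coordinates on $H^1(T_X)$ *marginal*. We use two facts from [BK, Ba].

- Give the coordinates on $H^q(\wedge^pT_X)$ weight $p+q-2$. Then $\Phi$ has weight $2n-6$, and the coordinate of the unit occurs only in its cubic part.
- The marginal subspace is the Kuranishi space of $X$. Along it, the third derivatives of $\Phi$ are the Yukawa couplings of $(X_t,\Omega_t)$. Here the Hodge cohomology of $X_t$ is identified with $\mathcal H$ by means of the conjugate Hodge filtration of $X$.

Regard $\delta=\omega*_\beta$, for $\omega\in H^1(\Omega_X^1)$, as a linear vector field on $H$.

**Corollary 3.3.** *Every monomial of $\delta\Phi$ has degree at least four in the non-marginal coordinates. If $n\le4$, then $\delta\Phi=0$.*

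*Proof.* All $X_t$ are projective, and $\omega$ stays of type $(1,1)$. The operator $\omega*_\beta$ is deformation invariant and shifts both filtrations by one. So it has a constant matrix in the flat frame. By Corollary 3.2 for $X_t$, it annihilates the tensor of third derivatives at each marginal $t$. The vector field $\delta$ vanishes there, since $\delta H^1(T_X)\subset H^2(\mathcal O_X)=0$. Hence all third derivatives of $\delta\Phi$ vanish on the marginal subspace, which is the first claim.

The series $\delta\Phi$ has weight $2n-6$. Apart from that of the unit, the non-marginal coordinates have weight at least $1$. The second claim follows. ∎

**Remark 3.1.** We expect $\delta\Phi=0$ in every dimension, but we do not prove it. The argument below involves the product of the BV QFT and not its BV operator.

### 3.3 Fano manifolds

**Corollary 3.4.** *If $-K_X$ is nef, then $c_1(X)*$ is $H$-linear. In particular, for a Fano manifold and any value of $q$, its generalized eigenspaces are $HH^*(X)$-submodules of $HH_*(X)$.*

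*Proof.* The terms with $d>0$ are $H$-linear by Theorem 3.1. Those with $d=0$ and $\beta\ne0$ vanish by the divisor axiom.

For $\beta=0$, let $\varrho$ be the curvature of a metric on $K_X^{-1}$. The commutator $[\varrho\wedge,\iota_\alpha]$ is, up to sign, contraction with $\varrho\,\lrcorner\,\alpha$. Under $\wedge^pT_X=\Omega_X^{n-p}\otimes K_X^{-1}$, this polyvector becomes $\pm\varrho\wedge\alpha=\pm[\bar\partial,\nabla^{1,0}]\alpha$. It is exact when $\bar\partial\alpha=0$. ∎

## 4. Proof of the Main Theorem

### 4.1 Setting up the parameter stacks

Embed $X$ in $\mathbb P^N$ and let $\ell\ge1$ be the degree of $\beta$. Let $\mathfrak M_k$ be the stack of genus zero prestable curves with markings $z_0,z_1,z_\infty,w_1,\dots,w_k$, and with non-negative integer weights of total $\ell$ on the components. A component of weight zero is called a *ghost*, and must carry at least three special points. The stack $\mathfrak M_k$ is étale over the stack of prestable curves, and $\mathfrak M_k\to\mathfrak M_{k-1}$ is the universal curve [Co, §2]. Put $\mathfrak M=\mathfrak M_0$, with universal curve $\pi:C\to\mathfrak M$.

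Stabilization is a flat map from $\mathfrak M_k$ to $\overline M_k:=\overline M_{0,k+3}$. It identifies the locus of smooth curves with $M_{0,k+3}$. On a smooth curve let $t$ be the coordinate with $t(z_i)=i$, and put $t_j=t(w_j)$. We omit pullbacks from the notation.

Let $M\to\mathfrak M$ be the derived stack of three-pointed genus zero stable maps $f:C\to X$ of class $\beta$. It is quasi-smooth and induces the usual virtual class [STV].

**Proposition 4.1.** *There is a stack $\mathfrak S$ over $\mathfrak M$, with a rank $n$ bundle $V$ on its universal curve and a section $s$ of $\Omega_{C/\mathfrak M}\otimes V$, which has the following properties.*

1. *The map $M\to\mathfrak M$ lifts to $\mathfrak S$, and $(V,s)$ pulls back to $(f^*T_X,df)$.*
2. *At each geometric point, $V$ has degree $d$ and has non-negative degree on every component. The section $s$ gives a non-zero map $T_B\to V|_B$ on every component $B$ which is not a ghost.*
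3. *Locally over a smooth $\mathfrak M$-stack, $\mathfrak S$ is the geometric realization of a simplicial scheme whose terms are smooth over $\mathfrak M$.*

The proof is in Appendix A. Put $\mathfrak S_k=\mathfrak S\times_{\mathfrak M}\mathfrak M_k$. We call the base changes of the schemes in (3) its *charts*. They are smooth over $\mathfrak M_k$, and sections on $\mathfrak S_k$ are the limit of sections on charts. This gives the following principle.

> **(E)** The sections of a vector bundle on $\mathfrak S_k$ form a set, and a section is determined by its restriction to the locus of smooth curves. A section on that locus extends if, on every chart, it has no pole at the generic points of the boundary divisors.

Let $T_C$ be the derived dual of $\Omega_{C/\mathfrak M}$. On $\mathfrak S$ define
$$\mathbb T=\mathrm{Cone}\big(R\pi_*T_C(-z_0-z_1-z_\infty)\xrightarrow{\,s\,}R\pi_*V\big).$$
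Infinitesimal automorphisms vanish on ghosts, so $\mathbb T$ has amplitude $[0,1]$ by (2). It has rank $e$, and evaluation defines a map $\mathbb T\to V_{z_0}\oplus V_{z_1}\oplus V_{z_\infty}$. On $M$ these become the tangent complex and the differential of $\mathrm{ev}:M\to X^3$. Put
$$\mathcal K=\det\mathbb T^\vee=(\det R\pi_*V)^{-1}\otimes K_{\mathfrak M},\qquad \Lambda_k=K_{\mathfrak M_k}\otimes K_{\mathfrak M}^{-1}\otimes K_{\overline M_k}^{-1}.$$
Over smooth curves, $K_{\mathfrak M}\otimes\Lambda_k$ has a canonical generator $\kappa$.

The generic curve of a boundary divisor of $\mathfrak M_k$ has two components $A$ and $B$, meeting at a node $\nu$. **We always let $B$ be the component containing at most one of $z_0,z_1,z_\infty$.**

**Lemma 4.2.** *If $B$ carries $m$ markings, then $\operatorname{ord}\kappa=-\max(0,2-m)$.*

*Proof.* For $m\ge2$ the curve is stable, and stabilization is étale there.

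Otherwise add $2-m$ points on $B$. Forgetting them, without contraction, gives a smooth chart of $\mathfrak M_k$ by an open set of a Deligne–Mumford space. Its relative canonical bundle is the product of the cotangent lines at the new points. Let $\zeta$ be a coordinate on $A$ near $\nu$, and let $\zeta_1$ and $\zeta_1+\varepsilon$ be the positions of the two points which specialize to $B$. Then $\varepsilon$ is an equation of the divisor.

The canonical bundle of the chart is generated by a generator of $K_{\overline M_k}$ times the forms $d\zeta$ at the new points. Each of the $2-m$ cotangent lines is generated by $d\zeta/\varepsilon$. Hence $\varepsilon^{2-m}\kappa$ is a generator. ∎

### 4.2 The correlator on smooth curves

Fix degrees with
$$a_0+a_1+a-\textstyle\sum_jp_j=e.\tag{4.1}$$
Over smooth curves we define a bundle map
$$F_k:\ \wedge^{a_0}V_{z_0}^\vee\otimes\wedge^{a_1}V_{z_1}^\vee\otimes\wedge^{a}V_{z_\infty}^\vee\otimes\bigotimes_j\wedge^{p_j}V_{w_j}\longrightarrow\mathcal K\otimes\Lambda_k .$$

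Let $W=\sum w_j$. Locally choose a large effective divisor $G$ away from the markings, and put
$$E^0=H^0(V(G)),\qquad\widetilde E=H^0(V(G+W)),\qquad E^1=H^0(V(G)|_G).$$
Let $u:\widetilde E\to E^1$ be the restriction map, and let $\det u\in\wedge^{\operatorname{rk}E^1}\widetilde E^\vee\otimes\det E^1$ be the product of its rows. Let $h_i:\widetilde E\to V_{z_i}$ be evaluation.

The vector field
$$\gamma=t(1-t)\,\partial_t$$
trivializes the tangent lines $T_{w_j}$. Taking polar parts therefore identifies $\widetilde E/E^0$ with $\bigoplus V_{w_j}$. Choose a splitting $v\mapsto\tilde v$, and set
$$F_k(y,y',x,\alpha_1,\dots,\alpha_k)=\iota_{\tilde\alpha_1}\cdots\iota_{\tilde\alpha_k}\big(h_0^*y\cdot h_1^*y'\cdot h_\infty^*x\cdot\det u\big)\Big|_{E^0}\otimes\kappa .\tag{4.2}$$
By (4.1), the first factor lies in $\det E^{0\vee}\otimes\det E^1=(\det R\pi_*V)^{-1}$.

Changing the splitting adds contractions, by vectors in $E^0$, of forms of degree greater than $\operatorname{rk}E^0$. These restrict to zero. Enlarging $G$ adds an acyclic block, which does not change (4.2) under the usual identification of determinants. Thus $F_k$ is well defined.

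### 4.3 The poles of the correlator

Let $D_\infty\subset\overline M_k$ be the sum of the boundary divisors whose node separates $z_\infty$ from both $z_0$ and $z_1$. For $k\ge1$ and $i=0,1$, let $D_i$ be the divisor on which $w_k$ and $z_i$ lie alone on one component. Its preimage in $\mathfrak M_k$ is a reduced divisor $\Sigma_i+R_i$. On $\Sigma_i$ that component is generically a ghost, and on $R_i$ it is not. The divisor $\Sigma_i$ is the image of the section $\sigma_i:\mathfrak M_{k-1}\to\mathfrak M_k$ given by $z_i$.

Put $a'=a$ if $d=0$, and $a'=a-1$ if $d>0$.

**Proposition 4.3.** *The map $F_0$ extends to $\mathfrak S$. For $k\ge1$, the map $F_k$ extends to $\mathfrak S_k$ with values in $\mathcal K\otimes\Lambda_k(a'D_\infty-R_0-R_1)$.*

We need two estimates. Let $\mathcal C$ be a regular family of genus zero curves over a discrete valuation ring, with special fibre $C_0=A\cup_\nu B$. For a bundle $V'$ with no cohomology on the generic fibre, let $\theta(V')$ be the length of $H^1(\mathcal C,V')$. This is the valuation of the determinant of any square matrix representing $R\Gamma(\mathcal C,V')$.

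**Lemma 4.4.** *We have*
$$\theta(V')\ge h^0(B,V'(-\nu))+h^0(A,V'(-\nu)),\tag{4.3}$$
$$\theta(V')\ge\deg V'|_B+h^0(B,V'(-2\nu))+h^0(A,V').\tag{4.4}$$

*Proof.* The valuation of a determinant is at least the corank of its reduction, which here is $h^0(C_0,V')$. Sections on one component which vanish at $\nu$ extend by zero. This gives (4.3).

Since $\chi(C_0,V')=0$ and $\chi(B,V'(-\nu))=\deg V'|_B$, we have $\chi(A,V')=-\deg V'|_B$. The sequence $0\to V'(-A)\to V'\to V'|_A\to0$ then gives
$$\theta(V')=\theta(V'(-A))+\deg V'|_B .$$
The bundle $\mathcal O(-A)$ restricts to $\mathcal O(-\nu)$ on $B$ and to $\mathcal O(\nu)$ on $A$. Apply (4.3) to $V'(-A)$. ∎

*Proof of Proposition 4.3.* By (E), we may work over the local ring of a chart at the generic point of a boundary divisor. The family $\mathcal C$ is regular, because the chart is smooth over $\mathfrak M_k$. Choose bases of $V$ along the markings. By linearity we may assume that all inputs are monomials in these bases, and that $F_k$ is non-zero on them.

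Let $V'$ be the following elementary modification of $V$. At $w_j$ we allow simple poles in the directions occurring in $\alpha_j$. At $z_0,z_1,z_\infty$ we require the covectors occurring in $y,y',x$ to vanish. Then $\chi(V')=0$ by (4.1), and the chosen bases give
$$\det R\Gamma(V')\cong\det R\Gamma(V)\otimes\bigotimes_jT_{w_j}^{\otimes p_j}.$$
Up to sign, the first factor of (4.2) is the determinant of a square matrix representing $R\Gamma(V')$ on the generic fibre. Its rows are those of $u$ and the chosen covectors. Its columns are a basis of $E^0$ and the lifts of the chosen polar parts $v\otimes\gamma(w_j)$. Hence
$$\operatorname{ord}F_k=\theta(V')+\sum_jp_j\operatorname{ord}\gamma(w_j)+\operatorname{ord}\kappa .\tag{4.5}$$

The form $dt/t(1-t)$ dual to $\gamma$ is the section of $\omega_{\mathcal C}(z_0+z_1)$ with residues $\pm1$. It generates this bundle if $\nu$ separates $z_0$ from $z_1$. Otherwise its divisor is $B$. Let $J$ index the points $w_j$ on $B$, and put $p_J=\sum_{j\in J}p_j$. The middle term of (4.5) is $-p_J$ if $z_0,z_1\in A$, and is zero otherwise.

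Let $d_B=\deg V|_B\ge0$. On a component which is not a ghost, $s$ embeds the vector fields vanishing at the $z_i$ into the sections of $V'$. There are three cases.

*Case 1: $B$ contains $z_0$ or $z_1$.* If $B$ is not a ghost, it has a vector field vanishing at this marking and at $\nu$. So $\theta\ge1$ by (4.3).

- If $J=\emptyset$, then $B$ is not a ghost and $\operatorname{ord}\kappa=-1$. Thus $\operatorname{ord}F_k\ge0$.
- If $J\ne\emptyset$, then $\operatorname{ord}F_k=\theta$. This is non-negative, and it is positive unless $B$ is a ghost. In particular $F_k$ vanishes on $R_0$ and $R_1$.

*Case 2: $B$ contains no $z_i$.* Here $\deg V'|_B=d_B+p_J$.

- If $J=\emptyset$, then $B$ is not a ghost. As $h^0(T_B(-\nu))=2$, (4.3) gives $\theta\ge2=-\operatorname{ord}\kappa$.
- If $|J|=1$, then $B$ is not a ghost. As $h^0(T_B(-2\nu))=1$, (4.4) gives $\theta\ge p_J+1=p_J-\operatorname{ord}\kappa$.
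- If $|J|\ge2$, then $\operatorname{ord}\kappa=0$, and (4.4) gives $\theta\ge p_J$.

In each instance $\operatorname{ord}F_k\ge0$.

*Case 3: $B$ contains $z_\infty$.* If $J=\emptyset$, we get $\operatorname{ord}F_k\ge0$ as in Case 1. Otherwise the divisor occurs with multiplicity one in the preimage of $D_\infty$. Now $\deg V'|_B=d_B+p_J-a$, so (4.4) and (4.5) give
$$\operatorname{ord}F_k\ge-a+d_B+h^0(A,V').$$
If $A$ is not a ghost, its vector field vanishing at $z_0$ and $z_1$ shows that $h^0(A,V')\ge1$. If $A$ is a ghost, then $d_B=d$, because $V$ is trivial on ghosts by its construction in Appendix A. Either way $\operatorname{ord}F_k\ge-a'$. ∎

### 4.4 Collision of an observable with a state

Adjunction for $\Sigma_i$ and for $D_i\cong\overline M_{k-1}$ gives $\sigma_i^*\Lambda_k(-R_i)\cong\Lambda_{k-1}$. This isomorphism matches the generators $\kappa$. The divisor $D_\infty$ restricts to the corresponding divisor of $\overline M_{k-1}$.

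**Lemma 4.5.** *On $\mathfrak S_{k-1}$ we have*
$$\sigma_0^*F_k=F_{k-1}(\iota_{\bar\alpha_k}y,\,y',\,x,\alpha_1,\dots,\alpha_{k-1}),$$
$$\sigma_1^*F_k=F_{k-1}(y,\,\iota_{\alpha_k}y',\,x,\alpha_1,\dots,\alpha_{k-1}).$$

*Proof.* By (E), it suffices to let $t_k$ tend to $0$ or $1$ on a smooth curve. For $v\in V_{w_k}$ choose $\hat v\in E^0$ with value $v$ at $w_k$, depending linearly on $v$ and regularly on $t_k$. In (4.2) take
$$\tilde v=\frac{t_k(1-t_k)}{t-t_k}\,\hat v .$$
Then
$$h_0(\tilde v)=(t_k-1)\hat v(z_0),\qquad h_1(\tilde v)=t_k\hat v(z_1),\qquad h_\infty(\tilde v)=0,$$
and $u(\tilde v)$ is divisible by $t_k(1-t_k)$. At $t_k=0$, contraction with $\tilde v$ therefore acts only on $y$, as $-\iota_v$. At $t_k=1$ it acts only on $y'$, as $\iota_v$. ∎

### 4.5 Integration

Let $P=\overline M_{0,3}(\mathbb P^N,\ell)\times X^3$. This is a smooth proper Deligne–Mumford stack, smooth over $\mathfrak M$. The natural map $\jmath:M\to P$ is a quasi-smooth closed immersion. Let $\mathcal N$ be its normal bundle, of rank $r=\dim P-e$. Then $\mathbb T|_M=[T_P\to\mathcal N]$ and $\mathcal K|_M=K_P\otimes\det\mathcal N$.

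For a quasi-smooth closed immersion, Grothendieck's formula reads $\jmath^!\mathcal O=\det\mathcal N[-r]$ [GR, Ch. 9, §7]. It gives Gysin maps
$$\jmath_*:H^m(M,\mathcal G\otimes\det\mathcal N)\to H^{m+r}(P,\mathcal G),$$
which are natural in $\mathcal G$ and commute with base change.

Let $M_k$ and $P_k$ be the base changes of $M$ and $P$ to $\mathfrak M_k$. The map $\rho:P_k\to\overline M_k$ is proper and flat between smooth stacks. It has relative dimension $e+r$ and relative dualizing sheaf $\omega_\rho=K_P\otimes\Lambda_k$.

Now take homogeneous classes $y,y',x\in\mathcal H$ and $\alpha_1,\dots,\alpha_k\in H$. Assume that (4.1) holds and that their sheaf cohomology degrees add up to $e$. Otherwise the matrix element (4.7) below is zero by type. Pull the classes back to $M_k$ along the markings and apply $F_k$, using Propositions 4.1(1) and 4.3. Then apply $\jmath_*$ and the trace of $\rho$:
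$$H^e\big(M_k,\mathcal K\otimes\Lambda_k(a'D_\infty)\big)\to H^{e+r}\big(P_k,\omega_\rho(a'D_\infty)\big)\to H^0\big(\overline M_k,\mathcal O(a'D_\infty)\big).$$
Call the result $\varphi_k(y,y')$.

**Proposition 4.6.** *There is a non-zero constant $c$, independent of the inputs, such that $\varphi_0(y,y')=c\,(y,x*_\beta y')$.*

The proof is in Appendix B.

**Lemma 4.7.** *For $k\ge1$, the function $\varphi_k$ is a polynomial in $t_1,\dots,t_k$ of total degree at most $a'$, and*
$$\varphi_k(y,y')|_{t_k=0}=\varphi_{k-1}(\iota_{\bar\alpha_k}y,y'),\qquad \varphi_k(y,y')|_{t_k=1}=\varphi_{k-1}(y,\iota_{\alpha_k}y').\tag{4.6}$$

*Proof.* The coordinates $t_j$ define Kapranov's birational morphism $\overline M_k\to\mathbb P^k$. It maps $D_\infty$ into the hyperplane at infinity, and it is an isomorphism over the generic point of that hyperplane. So $\varphi_k$ is regular on $\mathbb A^k$, with a pole of order at most $a'$ at infinity.

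For (4.6) we may assume that $t_1,\dots,t_{k-1}$ are general. The trace commutes with restriction to $D_i$, and $\rho^{-1}(D_i)=\Sigma_i\cup R_i$. By Proposition 4.3, our class comes from $\omega_\rho(-R_i)$. The restriction map from this sheaf factors as
$$\omega_\rho(-R_i)\to\omega_{\Sigma_i/D_i}\to\omega_{(\Sigma_i\cup R_i)/D_i}.$$
The second arrow is the push-forward of dualizing sheaves, so it preserves traces. We may therefore compute on $\Sigma_i=P_{k-1}$. The map $\jmath_*$ commutes with this restriction, and Lemma 4.5 gives (4.6). ∎

For $S\subset\{1,\dots,k\}$, let $t_S\in\{0,1\}^k$ be its indicator function and let $\alpha_S=\prod_{j\in S}\alpha_j$. By (4.6), (2.1) and Proposition 4.6,
$$\varphi_k(t_S)=c\,\big(y,\ \iota_{\alpha_{S^c}}(x*_\beta\iota_{\alpha_S}y')\big).$$
Therefore
$$\sum_S(-1)^{|S|}\varphi_k(t_S)=c\,\big(y,[\iota_{\alpha_1},\cdots[\iota_{\alpha_k},x*_\beta]\cdots]\,y'\big).\tag{4.7}$$
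If $k>a'$, every monomial of $\varphi_k$ omits some variable, so the left side is zero. The Poincaré pairing is non-degenerate, and Theorem 3.1 follows. ∎

## Appendix A

This appendix proves Proposition 4.1.

*Contracting the ghosts.* Locally on $\mathfrak M$, choose a line bundle $L$ on $C$ whose degrees are the weights. In genus zero it is unique up to a line bundle from the base. Its non-negative powers are globally generated on fibres and have no $H^1$. Hence
$$\bar C=\operatorname{Proj}\bigoplus_{m\ge0}\pi_*L^m$$
is a well-defined flat projective family over $\mathfrak M$, whose formation commutes with base change. The map $g:C\to\bar C$ is the standard contraction of each connected union of ghosts to a rational multiple point. The fibres of $\bar C$ are reduced curves, and $Rg_*\mathcal O_C=\mathcal O_{\bar C}$.

Consider the map of derived mapping stacks $\mathrm{Map}_{\mathfrak M}(\bar C,X)\to\mathrm{Map}_{\mathfrak M}(C,X)$. By the projection formula it is an isomorphism on tangent complexes. It is also injective on geometric points, so it is an open immersion. Its image contains $M$. Thus the universal map over the derived stack $M$ factors through some $\bar f:\bar C\to X$. The differential $d\bar f$ is a section of $\mathbb L\otimes\bar f^*T_X$, where $\mathbb L$ is the full cotangent complex of $\bar C/\mathfrak M$.

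*Definition of $\mathfrak S$.* Let $\mathfrak B$ be the stack of rank $n$ bundles $V$ on the fibres of $\bar C$ which have degree $d$ and non-negative degree on every component. These are open conditions. Since curves have no coherent $H^2$, the stack $\mathfrak B$ is smooth over $\mathfrak M$.

The complex $\mathcal E=R\Gamma(\bar C,\mathbb L\otimes V)$ on $\mathfrak B$ is pseudo-coherent, lies in degrees at most $1$, and commutes with derived base change. Consider the stack whose points over a derived scheme $T\to\mathfrak B$ are the maps $s:\mathcal O_T\to\mathcal E_T$. Let $\mathfrak S$ be the open substack on which $s$ is non-zero at the generic point of every component of every fibre of $\bar C$.

Pull $V$ back to $C$, where it is trivial on ghosts, and map $s$ by $g^*\mathbb L\to\Omega_{C/\mathfrak M}$. Property (2) then holds by construction. The pair $(\bar f^*T_X,d\bar f)$ gives property (1), because $\beta$ is admissible and the characteristic is zero.

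*Smoothness.* Over a smooth affine chart $U\to\mathfrak B$, represent $\mathcal E$ by a complex of vector bundles
$$\cdots\to\mathcal E^{-1}\to\mathcal E^0\to\mathcal E^1 .$$
Let $Z$ be the derived zero locus of $\mathcal E^0\to\mathcal E^1$ in the total space of $\mathcal E^0$. The stack of sections of $\mathcal E$ is the homotopy quotient of $Z$ by the simplicial vector bundle attached, by the Dold–Kan correspondence, to $\cdots\to\mathcal E^{-2}\to\mathcal E^{-1}$. It is therefore the realization of a simplicial object whose terms are vector bundles over $Z$. It remains to show that $Z$ is smooth over $\mathfrak M$ at each point lying over $\mathfrak S$.

At such a point $(V,s)$, consider the differential, relative to $\mathfrak M$, of the equation of $Z$. Since $T_{U/\mathfrak M}$ surjects onto $H^1(\mathcal End\,V)$, the cokernel of this differential is the cokernel of
$$H^1(\bar C,\mathcal End\,V)\xrightarrow{\ \cdot s\ }H^1(\bar C,\mathbb L\otimes V)=H^1(\bar C,\Omega_{\bar C}\otimes V).$$
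The last equality holds because $\mathbb L$ lies in degrees at most $0$ and $\bar C$ is a curve.

The sheaf map $\mathcal End\,V\to\Omega_{\bar C}\otimes V$ is onto at every smooth point where $s\ne0$. Its cokernel thus has finite support, and the map on $H^1$ is onto. So the equation of $Z$ is transverse, and $Z$ is an ordinary scheme smooth over $\mathfrak M$ near this point. ∎

## Appendix B

This appendix proves Proposition 4.6. We ignore signs and powers of $2\pi i$ which depend only on dimensions.

*Cofactors* (compare [LW, Lemma 4.1]). Let $\mathbb T$ be any perfect complex of amplitude $[0,1]$ and rank $e$, and let $h:\mathbb T\to\mathcal V$ be a map to a vector bundle. Given a presentation $\mathbb T=[E^0\xrightarrow{u}E^1]$, put
$$\mathrm{cof}(\xi)=h^*\xi\cdot\det u\in\det\mathbb T^\vee,\qquad\xi\in\wedge^e\mathcal V^\vee .$$
We claim that this defines a map independent of the presentation and compatible with pullback, also over derived bases.

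A local presentation is a map $E^1[-1]\to\mathbb T$ surjective on $H^1$, together with a lift of $h$ to $E^0$. These choices form a smooth stack. So the stack classifying triples $(\mathbb T,\mathcal V,h)$ has a smooth cover by the affine spaces of matrices $(u,h)$, and is itself smooth. It is therefore enough to check invariance over smooth schemes. There the formula is unchanged by a change of bases, by adding an acyclic summand, and by adding rows of $u$ to $h$. This proves the claim.

Apply this to the complex $\mathbb T$ of Section 4.1 and its evaluation map. Over smooth three-pointed curves we have $\mathbb T=R\pi_*V$, and $\mathrm{cof}$ is (4.2) with $k=0$. By (E), $\mathrm{cof}=F_0$ on $\mathfrak S$, and hence on $M$.

On $M$ we may use the presentation $[T_P\to\mathcal N]$. Let $\tau\in H^0(M,\Omega_P^r\otimes\det\mathcal N)$ be the $r$-th exterior power of its differential, and put
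$$\mathrm{cl}=\jmath_*\tau\in H^r(P,\Omega^r_P).$$
Let $\xi\in H^e(P,\Omega_P^e)$ be the pullback of $y\boxtimes y'\boxtimes x$ from $X^3$. Then $F_0(y,y',x)=\xi\cdot\tau$, so $\varphi_0=\int_P\xi\cdot\mathrm{cl}$. We must show that
$$\int_P\xi\cdot\mathrm{cl}=\int_{[M]^{\mathrm{vir}}}\xi .\tag{B.1}$$

*Comparison with the virtual class.* The definition of $\mathrm{cl}$ makes sense for a quasi-smooth closed immersion of codimension $r$ into any derived stack, with $\Omega^r$ replaced by the $r$-th exterior power of the cotangent complex. It commutes with pullback. For the derived zero locus of a section of a rank $r$ bundle $Q$, it equals $c_r(Q)$. Indeed, this case is pulled back from $BGL_r\subset[\mathbb A^r/GL_r]$, where $\mathrm{cl}$ is the usual cycle class.

Let $\mathcal D$ be the derived blow-up of $P\times\mathbb P^1$ along $M\times0$. We use the following properties from [KR, §4.1].

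- It contains $M\times\mathbb P^1$ as a quasi-smooth closed substack of codimension $r$.
- Its fibre over $0$ is the union of $\mathbb P(\mathcal N\oplus\mathcal O)$ and $\mathrm{Bl}_MP$.
- The first of these meets $M\times\mathbb P^1$ in the zero section, and the second is disjoint from $M\times\mathbb P^1$.

The zero section is the zero locus of the canonical section of the quotient bundle $Q$ on $\mathbb P(\mathcal N\oplus\mathcal O)$.

The ordinary blow-up along the classical truncation of $M\times0$ is a closed substack of $\mathcal D$. Its exceptional divisor is $\mathbb P(\mathfrak C\oplus\mathcal O)$, where $\mathfrak C\subset\mathcal N$ is the normal cone. Choose a resolution $Y$ of this blow-up which is an isomorphism over $\mathbb P^1\setminus0$, and whose fibre $Y_0$ has smooth components. Pull the class of $M\times\mathbb P^1$ back to $\lambda\in H^r(Y,\Omega_Y^r)$.

The divisors $Y_\infty=P$ and $Y_0$ are linearly equivalent, so
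$$\int_P\xi\cdot\mathrm{cl}=\int_{[Y_0]}\xi\cdot\lambda .$$
On a component of $Y_0$ mapping into $\mathrm{Bl}_MP$, the class $\lambda$ is zero. On one mapping into $\mathbb P(\mathcal N\oplus\mathcal O)$, it is $c_r(Q)$. By the projection formula, the right side equals
$$\int_{[\mathbb P(\mathfrak C\oplus\mathcal O)]}\xi\cdot c_r(Q)=\int_{0^!_{\mathcal N}[\mathfrak C]}\xi .$$
Finally, $0^!_{\mathcal N}[\mathfrak C]=[M]^{\mathrm{vir}}$ by [BF, §5]. This proves (B.1). ∎
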